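\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\e{\varepsilon}
\def\id{\mathrm{id}}
\def\rot{\operatorname{rot}}
\def\dist{\operatorname{dist}}
\def\dG{d_\Gamma}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{problem}{Problem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{add}[theorem]{Addendum}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Bootstrap for Diophantine translations]{Bootstrap for conjugacies to Diophantine translations of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Herman--Yoccoz linearization theorem to tori of every dimension, under a hypothesis which is necessary and which is vacuous on the circle. Let $f$ be a $C^\infty$ diffeomorphism of $\T^d$, homotopic to the identity, whose iterates have uniformly bounded conformal distortion. If the rotation vector of $f$ is Diophantine, then $f$ is $C^\infty$ conjugate to a translation. No closeness to the translation is assumed. In particular, every $C^1$, bi-Lipschitz or quasiconformal conjugacy between a $C^\infty$ diffeomorphism and a Diophantine translation is $C^\infty$. The same method proves the Flaminio--Katok conjecture on Anosov diffeomorphisms with smooth foliations in a neighborhood of every hyperbolic toral automorphism.
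\end{abstract}
\maketitle

\section{Introduction}

A vector $\alpha\in\R^d$ defines the translation $x\mapsto x+\alpha$ of $\T^d=\R^d/\Z^d$. The vector and the translation are called {\it Diophantine} if there are $c_0,\tau>0$ such that
\[
\dist(\langle p,\alpha\rangle,\Z)\ge c_0|p|^{-\tau}\quad\text{for all } p\in\Z^d\setminus\{0\}.
\]
Herman~\cite{H} and Yoccoz~\cite{Y} proved that a smooth circle diffeomorphism with Diophantine rotation number is smoothly conjugate to a rotation. (Here and below {\it smooth} stands for $C^\infty$.) For $d\ge2$ it is a well known question whether a conjugacy between a smooth diffeomorphism and a Diophantine translation has to be smooth; see the problem survey~\cite{FKr}. As far as we know, this has been open even for $C^1$ conjugacies.

The {\it dilatation} of a diffeomorphism $g$ at $x$ is $\|Dg(x)\|\,\|Dg(x)^{-1}\|$. A group of diffeomorphisms is {\it uniformly quasiconformal} if the dilatations of all its elements have a common bound. A diffeomorphism is called uniformly quasiconformal if the group of its iterates is. Every circle diffeomorphism has this property, and so does every diffeomorphism which is $C^1$ conjugate to a translation. We will see in~\ref{sec_top} that a uniformly quasiconformal diffeomorphism of $\T^d$ homotopic to the identity has a well defined rotation vector.

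\begin{maintheorem}
Let $f\colon\T^d\to\T^d$, $d\ge2$, be a smooth diffeomorphism which is homotopic to the identity and uniformly quasiconformal. If its rotation vector $\alpha$ is Diophantine, then $f$ is smoothly conjugate to the translation by $\alpha$.
\end{maintheorem}

\begin{cor}\label{cor_boot}
Let $h$ be a homeomorphism which conjugates a smooth diffeomorphism of $\T^d$, $d\ge2$, to a Diophantine translation. If $h$ is quasiconformal, for instance bi-Lipschitz or a $C^1$ diffeomorphism, then $h$ is a smooth diffeomorphism.
\end{cor}

\begin{add}[Commuting diffeomorphisms]\label{add_comm}
Let $f_1,\dots,f_m$ be commuting smooth diffeomorphisms of $\T^d$, $d\ge 2$, which are homotopic to the identity and generate a uniformly quasiconformal group. Assume that their rotation vectors satisfy
\begin{equation}\label{eq_dioph}
\max_i\,\dist(\langle p,\alpha_i\rangle,\Z)\ge c_0|p|^{-\tau}\quad\text{for all } p\in\Z^d\setminus\{0\}.
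\end{equation}
Then one smooth diffeomorphism conjugates each $f_i$ to the translation by $\alpha_i$.
\end{add}

For $d=1$ this statement is the theorem of Fayad and Khanin~\cite{FKh}. For $d\ge2$ the general linearization theorems known to us are local. They rest on the KAM method and require $f$ to be close to the translation in a topology which depends on $\tau$; see~\cite{Mo,H,Ka}. They upgrade a conjugacy to a smooth one only when it already has a number of derivatives which grows with $\tau$. Bounded conformal distortion was used as a substitute for dimension one by Norton and Sullivan~\cite{NS}, in their Denjoy theorem for $\T^2$. For hyperbolic toral automorphisms, the passage from $C^1$ to $C^\infty$ conjugacy was made under an irreducibility assumption in~\cite{KSW}; that setting has hyperbolicity, which is absent here.

Our scheme comes from Gogolev's bootstrap for Anosov automorphisms of $\T^3$~\cite{G}. There the return map of the strong unstable foliation is conjugate to a Diophantine translation. It is made an isometry by a change of metric, and derivatives are then gained from a cohomological equation over the translation. The smoothness of the conjugacy of return maps had to be established first, by means of an Anosov map induced on the space of leaves. We keep the change of metric and the cohomological equation, and we do without the Anosov map. The new point is that high derivatives are almost subadditive under composition of almost isometries. This bounds the $k$-th derivative of $f^n$ by a power of $n$ {\it which does not depend on} $k$, and such a loss is absorbed by the Diophantine condition. The averaging formula for the conjugacy and the use of interpolation inequalities go back to Herman~\cite{H}.

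When dynamics on the space of leaves is available, it replaces the bound on distortion. Let $L$ be a hyperbolic automorphism of $\T^d$ with splitting $\R^d=E^s\oplus E^u$. Let $\mu_-\le\mu_+$ be the extreme moduli of its unstable eigenvalues, let $\lambda_-$ be the smallest modulus of a stable eigenvalue, and put
\[
\nu(L)=\frac{\log\mu_+-\log\lambda_-}{\log\mu_-},\qquad \ell=\lfloor\nu(L)\rfloor+1 .
\]
For $f$ near $L$ denote by $h$ the conjugacy close to the identity, $h\circ f=L\circ h$, and by $h^u$ the $E^u$-component of its lift.

\begin{theorem}\label{thm_anosov}
For every $\nu>\nu(L)$ there is a $C^\ell$ neighborhood $\mathcal U$ of $L$ with the following property. If $f\in\mathcal U$ is smooth and its stable foliation is $C^\nu$, then $h^u$ is a smooth submersion, and the stable foliation of $f$ is smoothly equivalent to that of $L$.
\end{theorem}

\begin{cor}\label{cor_anosov}
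Every hyperbolic toral automorphism $L$ has a neighborhood, in a $C^l$ topology with $l$ finite, in which each smooth diffeomorphism with smooth stable and unstable foliations is smoothly conjugate to $L$.
\end{cor}

\begin{remark}
The threshold is sharp when $L$ has a single stable modulus and a single unstable modulus. In that case, for $\nu<\nu(L)$, all small perturbations have a $C^\nu$ stable foliation by the $C^r$ section theorem~\cite{HPS}. The conclusion fails for those which change the unstable Jacobian at the fixed point.
\end{remark}

Corollary~\ref{cor_anosov} is the local case of a conjecture of Flaminio and Katok~\cite{FlK}, who treated symplectic diffeomorphisms of $\T^4$. The other results we know in this direction assume an invariant connection or symplectic form~\cite{BL}, or concern foliations of codimension one~\cite{HK,Gu}. Hasselblatt~\cite{Ha} showed that a sufficiently regular Anosov splitting is smooth, and Kalinin and Sadovskaya~\cite{KS} derived rigidity from regularity of {\it weak} foliations. Theorem~\ref{thm_anosov} requires no invariant structure, no irreducibility and no information on periodic data.

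We stress that we do not treat arbitrary topological conjugacies to translations, nor Anosov diffeomorphisms far from linear ones. The next case to consider seems to be the following.

\begin{problem}
Let $h$ conjugate a smooth diffeomorphism of $\T^2$ to a Diophantine translation. Assume that $h$ and $h^{-1}$ are H\"older continuous with every exponent less than $1$. Is $h$ smooth?
\end{problem}

Section~\ref{sec_prelim} collects the tools. The Main Theorem, Addendum~\ref{add_comm} and Corollary~\ref{cor_boot} are proved in Section~\ref{sec_main}. Theorem~\ref{thm_anosov} and its corollary are proved in Section~\ref{sec_anosov}.

\section{Preliminaries}\label{sec_prelim}

We write $\|\cdot\|_0$ for the supremum norm. Derivatives $D^kg$ are measured by the operator norm of multilinear maps.

\subsection{Quasiconformal maps}
Let $\eta$ be an increasing homeomorphism of $[0,\infty)$. A homeomorphism $g$ of $\R^d$ is {\it $\eta$-quasisymmetric} if
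\[
|x-y|\le t|x-z|\quad\Longrightarrow\quad |gx-gy|\le\eta(t)|gx-gz|.
\]
For $d\ge2$ we use the following classical facts; see~\cite{V,Hei}.
\begin{enumerate}
\item[(Q1)] A diffeomorphism of $\R^d$ with dilatation at most $K$ is $\eta$-quasisymmetric, where $\eta$ depends only on $K$ and $d$. Quasisymmetric homeomorphisms are quasiconformal.
\item[(Q2)] Let $g_n$ be $\eta$-quasisymmetric, with $g_n(0)=0$ and $|g_n(e_1)|$ bounded away from $0$ and $\infty$. Then a subsequence converges locally uniformly to an $\eta$-quasisymmetric homeomorphism of $\R^d$.
\item[(Q3)] If, in addition, the dilatations of $g_n$ tend to $1$ locally uniformly, then the limit is $1$-quasiconformal, and hence a similarity.
\end{enumerate}
We also need two results on transformation groups. By a theorem of Martin~\cite{Mar}, a compact group which acts effectively on a Riemannian manifold by quasiconformal homeomorphisms is a Lie group. By a theorem of Newman~\cite{N}, homeomorphisms of a given prime order of a closed connected manifold cannot accumulate at the identity.

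\subsection{Invariant conformal structures}
The next lemma is a case of a theorem of Coronel, Navas and Ponce~\cite{CNP}. We include the short proof.

\begin{lemma}\label{lemma_conf}
Let a uniformly quasiconformal group of diffeomorphisms act minimally on $\T^d$. Then there is a continuous map $A\colon\T^d\to SL(d,\R)$ such that $A(gx)Dg(x)A(x)^{-1}$ is a conformal matrix for all $x$ and all $g$ in the group.
\end{lemma}

\begin{proof}
The space $\mathcal P=SL(d,\R)/SO(d)$ of conformal structures on $\R^d$ is complete, simply connected and non-positively curved. Linear maps act on it by isometries. Let $\sigma_0$ be the standard structure and let $Z\subset\T^d\times\mathcal P$ be the closure of the set of all pairs $(x,Dg(x)^*\sigma_0)$. This set is compact, and its fibers satisfy $Dg(x)^*Z_{gx}=Z_x$.

The circumradius of $Z_x$ is an invariant upper semicontinuous function of $x$. By minimality it is a constant $R$. Let $\sigma(x)$ be the circumcenter of $Z_x$. Suppose that $x_n\to x$ and $Z_{x_n}\to Z'$ in the Hausdorff metric. Then $Z'$ has circumradius $R$, and $\sigma(x_n)$ converges to its circumcenter. Since $Z'\subset Z_x$ lies in the ball of radius $R$ about $\sigma(x)$, this circumcenter is $\sigma(x)$. Thus $\sigma$ is a continuous invariant conformal structure. Take for $A$ the positive square root of its matrix.
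\end{proof}

\subsection{Compositions of almost isometries}
Given $k\ge1$ and $\beta\in(0,1)$, denote by $[\varphi]$ the $\beta$-H\"older seminorm of $D^k\varphi$.

\begin{lemma}\label{lemma_comp}
Fix $k$, $\beta$, $B$ and $\theta>0$. There is $\e>0$ such that the following holds.
\begin{enumerate}
\item[(a)] Let $k\ge2$. Let $\varphi,\psi$ be $C^k$ maps from the unit ball to $\R^d$ which fix $0$, have $k$-th derivatives bounded by $B$, and are uniformly $\e$-close to orthogonal linear maps. Then
\[
\|D^k(\varphi\circ\psi)(0)\|\le\|D^k\varphi(0)\|+\|D^k\psi(0)\|+\theta .
\]
\item[(b)] Let $\varphi,\psi\colon\R^d\to\R^d$ be uniformly $\e$-close to the identity, with $[\varphi],[\psi]\le B$. Then $[\varphi\circ\psi]\le[\varphi]+[\psi]+\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By the interpolation inequalities, as $\e\to0$ the first derivatives approach the orthogonal maps, and the derivatives of orders $2,\dots,k-1$ tend to $0$. By the chain rule,
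\[
D^k(\varphi\circ\psi)=D^k\varphi\,(D\psi,\dots,D\psi)+D\varphi\, D^k\psi+\cdots ,
\]
where each omitted term has a factor of order between $2$ and $k-1$. This gives the estimate.

(b) Now interpolation shows that $\varphi-\id$ and $\psi-\id$ tend to $0$ in the $C^k$ norm. In particular the $\beta$-H\"older seminorms of the derivatives of orders $1,\dots,k-1$ tend to $0$. Estimate the seminorm of each term of $D^k(\varphi\circ\psi)$ by the product rule. The contributions in which the seminorm falls on $D^k\varphi$ or on $D^k\psi$ add up to at most $(1+o(1))([\varphi]+[\psi])$. All the others tend to $0$.
\end{proof}

\subsection{Averages over Diophantine translations}
For $j\in\Z^m$ write $j\cdot\alpha=\sum_i j_i\alpha_i$.

\begin{lemma}\label{lemma_rate}
Assume~\eqref{eq_dioph} and let $u\colon\T^d\to\R^d$ be H\"older continuous. Then there are $a,C>0$ such that for all $y\in\T^d$ and $n\ge1$
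\[
\Big|\,n^{-m}\sum_{j\in\{0,\dots,n-1\}^m}u(y+j\cdot\alpha)-\int u\,\Big|\le Cn^{-a}.
\]
\end{lemma}

\begin{proof}
Let $\gamma\in(0,1)$ be a H\"older exponent of $u$. The Fej\'er mean of $u$ of degree $Q$ is $CQ^{-\gamma}$-close to $u$. It has the same integral as $u$, and its Fourier coefficients are bounded by $\|u\|_0$. By~\eqref{eq_dioph}, the average of a character $e^{2\pi i\langle p,y\rangle}$, $p\ne0$, is at most $C|p|^\tau/n$ in modulus. So the left hand side is at most $CQ^{-\gamma}+CQ^{d+\tau}/n$. Take $Q=\lceil n^{1/(d+\tau+1)}\rceil$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec_main}

We prove Addendum~\ref{add_comm}; the Main Theorem is the case $m=1$. Choose lifts $F_i\colon\R^d\to\R^d$ of $f_i$. Let $\Gamma$ be the group generated by $F_1,\dots,F_m$ and the integer translations. Every element of $\Gamma$ commutes with the integer translations. By (Q1) all elements of $\Gamma$ are $\eta$-quasisymmetric with the same $\eta$. Taking $z=x+e_1$ in the definition, we get
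\begin{equation}\label{eq_equi}
|gx-gy|\le\eta(|x-y|)\quad\text{for all } g\in\Gamma,\ x,y\in\R^d .
\end{equation}

\subsection{The topological conjugacy}\label{sec_top}
Let $\bar\Gamma$ be the closure of $\Gamma$ under uniform convergence. It is a group of $\eta$-quasisymmetric homeomorphisms which satisfy~\eqref{eq_equi}. By the Arzel\`a--Ascoli theorem, $G=\bar\Gamma/\Z^d$ is a compact group of homeomorphisms of $\T^d$.

For $g\in\bar\Gamma$ the map $g-\id$ is periodic, and by~\eqref{eq_equi} its oscillation is bounded by a uniform constant $C_0$. Hence $|g^{i+j}(0)-g^i(0)-g^j(0)|\le C_0$. Therefore the {\it rotation vector} $\rot(g)=\lim g^j(0)/j$ exists, and $|g^j(0)/j-\rot(g)|\le C_0/j$. It follows that $\rot$ is continuous and that
\begin{equation}\label{eq_rot}
|gx-x-\rot(g)|\le2C_0\quad\text{for all } x .
\end{equation}
By definition $\alpha_i=\rot(F_i)$.

If $g,g'\in\Gamma$, then $g'gg'^{-1}=g+p$ for some $p\in\Z^d$. The map $g'g^jg'^{-1}=g^j+jp$ stays at a bounded distance from $g^j$ by~\eqref{eq_equi}, so $p=0$. Thus $\bar\Gamma$ is abelian, and~\eqref{eq_rot} shows that $\rot$ is a homomorphism.

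\begin{lemma}\label{lemma_top}
The map $\rot\colon\bar\Gamma\to\R^d$ is an isomorphism of topological groups. There is a homeomorphism $h$ of $\R^d$ such that $h(gx)=h(x)+\rot(g)$ for all $g\in\bar\Gamma$.
\end{lemma}

\begin{proof}
By~\eqref{eq_dioph} the subgroup $\rot(\Gamma)$ is dense. By~\eqref{eq_equi} and~\eqref{eq_rot} the map $\rot$ is proper. Hence it is onto and its kernel is compact. The kernel embeds in $G$, which is a Lie group by Martin's theorem. If the kernel were non-trivial, it would contain an element $g$ of prime order. The maps $x\mapsto g(qx)/q$, $q=1,2,\dots$, descend to homeomorphisms of $\T^d$ of the same order. By~\eqref{eq_rot} they converge to the identity, contrary to Newman's theorem. This proves the first claim.

Let $g_v$ be the element with rotation vector $v$, and put
\[
h(x)=\int_{[0,1]^d}(g_vx-v)\,dv .
\]
The integrand is periodic in $v$, so $h(g_wx)=h(x)+w$. The orbit map $v\mapsto g_v(0)$ is continuous and lies at a bounded distance from the identity. Therefore it is onto. Since $h(g_v(0))=h(0)+v$, the map $h$ is a homeomorphism.
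\end{proof}

In particular $\Gamma$ acts minimally on $\T^d$, and Lemma~\ref{lemma_conf} gives a continuous periodic map $A$. In the rest of this section $C$ denotes constants which depend only on $\eta$, $d$ and the bounds on $\|A^{\pm1}\|$, unless another dependence is indicated.

\subsection{Charts in which the iterates are almost isometries}
The formula
\[
\dG(x,y)=\sup_{g\in\Gamma}|gx-gy|
\]
defines a $\bar\Gamma$-invariant metric on $\R^d$ with $|x-y|\le\dG(x,y)\le\eta(|x-y|)$. It inherits quasisymmetry:
\begin{equation}\label{eq_qs}
|x-y|\le t|x-z|\quad\Longrightarrow\quad\dG(x,y)\le\eta(t)\,\dG(x,z).
\end{equation}
For $x\in\R^d$ and $r>0$ define a length and an affine chart by
\[
s(x,r)=\max\{|A(x)(y-x)|:\dG(x,y)\le r\},\qquad P_{x,r}(\xi)=x+s(x,r)A(x)^{-1}\xi .
\]
The function $s(\cdot,r)$ is periodic, bounded away from zero, and at most $Cr$. The maximum is attained at a point $y$ with $\dG(x,y)=r$. Comparing with this point by means of~\eqref{eq_qs}, we obtain
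\begin{equation}\label{eq_chart}
\frac{r}{\eta(C/|\xi|)}\le\dG(x,P_{x,r}\xi)\le r\,\eta(C|\xi|),\qquad \xi\ne0 .
\end{equation}

\begin{lemma}\label{lemma_s}
There are $\Lambda>1$ and $\kappa\in(0,1/2)$ such that for all $x$ and $r$
\begin{equation}\label{eq_scale}
\kappa\, s(x,r)\le s(x,r/\Lambda)\le\tfrac12\, s(x,r).
\end{equation}
If $\dG(x,y)\le Br$, then $s(x,r)/s(y,r)$ is bounded above and below by positive constants which do not depend on $x$, $y$, $r$.
\end{lemma}

\begin{proof}
Let $t=s(x,r/\Lambda)/s(x,r)$. The point which realizes $s(x,r/\Lambda)$ is $P_{x,r}\xi$ with $|\xi|=t$. By~\eqref{eq_chart}, $\eta(C/t)\ge\Lambda$ and $\eta(Ct)\ge1/\Lambda$. For $\Lambda>\eta(2C)$ this gives~\eqref{eq_scale}.

For the second claim, the $\dG$-ball of radius $r$ about $x$ lies in the ball of radius $(B+1)r$ about $y$. Hence $s(x,r)\le Cs(y,(B+1)r)$. Now apply~\eqref{eq_scale} a bounded number of times, and exchange $x$ and $y$.
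\end{proof}

For $g\in\Gamma$ consider the rescaled maps
\[
g_{x,r}=P_{gx,r}^{-1}\circ g\circ P_{x,r}.
\]
They fix the origin and satisfy $(gg')_{x,r}=g_{g'x,r}\circ g'_{x,r}$.

\begin{lemma}\label{lemma_flat}
Let $g_n\in\Gamma$, $x_n\in\R^d$ and $r_n\to0$. Then a subsequence of the maps $\varphi_n=(g_n)_{x_n,r_n}$ converges locally uniformly to an orthogonal linear map.
\end{lemma}

\begin{proof}
The maps $\varphi_n$ are uniformly quasisymmetric. Let $E_n$ and $E_n'$ be the closed $\dG$-balls of radius $r_n$ about $x_n$ and $g_nx_n$, read in the corresponding charts. Then $\varphi_n(E_n)=E_n'$, and the maximum of $|\xi|$ on each of these two sets equals $1$. So $\varphi_n$ sends some unit vector into the closed unit ball, and sends some point of the closed unit ball to a unit vector. By quasisymmetry, $|\varphi_n(e_1)|$ is bounded away from $0$ and $\infty$, and (Q2) applies.

Up to a scalar factor, $D\varphi_n(\xi)=A(g_nx_n)Dg_n(y_n)A(x_n)^{-1}$, where $y_n=P_{x_n,r_n}\xi$. For bounded $\xi$ we have $|y_n-x_n|\to0$, and then $|g_ny_n-g_nx_n|\to0$ by~\eqref{eq_equi}. The map $A$ is uniformly continuous and $A(g_ny_n)Dg_n(y_n)A(y_n)^{-1}$ is conformal. Therefore the dilatation of $\varphi_n$ tends to $1$ locally uniformly. By (Q3) the limit is a linear similarity. The two points found in the first paragraph show that its ratio is at most $1$ and at least $1$.
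\end{proof}

\subsection{H\"older continuity of the inverse conjugacy}

\begin{lemma}\label{lemma_holder}
The map $h^{-1}$ is H\"older continuous.
\end{lemma}

\begin{proof}
The group $\bar\Gamma$ is abelian and transitive. Hence the number $|g|=\dG(x,gx)$ does not depend on $x$. By~\eqref{eq_chart} there are $t_0,t_1>0$ such that $\dG(x,P_{x,r}\xi)=r$ implies $|\xi|\ge t_0$, and $|\xi|\ge t_1$ implies $\dG(x,P_{x,r}\xi)\ge2r$. Fix an integer $J>\max(2,t_1/t_0)$. We claim that for some $r_0>0$
\begin{equation}\label{eq_double}
|g^J|\ge2|g|\quad\text{whenever } g\in\Gamma \text{ and } |g|\le r_0 .
\end{equation}

Otherwise there are $g_n\in\Gamma$ with $r_n=|g_n|\to0$ and $|g_n^J|<2r_n$. Put $P_n=P_{0,r_n}$ and $\psi_n=P_n^{-1}g_nP_n$. Then $t_0\le|\psi_n(0)|\le1$ and
\[
\psi_n(\xi)=\psi_n(0)+\frac{s(g_n0,r_n)}{s(0,r_n)}\,A(0)A(g_n0)^{-1}\,(g_n)_{0,r_n}(\xi).
\]
By Lemmas~\ref{lemma_s} and~\ref{lemma_flat}, a subsequence of $\psi_n$ converges to a similarity $\psi$.

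Suppose that $|\psi_n(\xi)-\xi|\ge\e|\xi|$, and let $y=P_n\xi$. Then $|y|\le C\e^{-1}|y-g_ny|$, so~\eqref{eq_qs} gives $\dG(0,y)\le\eta(C/\e)r_n$. By~\eqref{eq_chart} this bounds $|\xi|$ in terms of $\e$ alone. Consequently $|\psi(\xi)-\xi|=o(|\xi|)$ at infinity, and $\psi$ is a translation. Thus $|\psi_n^J(0)|\to J|\psi(0)|>t_1$. Hence $|g_n^J|\ge2r_n$ for large $n$, a contradiction.

Choose $\e_0>0$ such that $|g_v|\le r_0$ for $|v|\le\e_0$. If $v\in\rot(\Gamma)$ and $J^i|v|\le\e_0$, then~\eqref{eq_double} gives $|g_v|\le2^{-i}r_0$. Since $\rot(\Gamma)$ is dense, we get $|g_v|\le\mathrm{const}\,|v|^{\log2/\log J}$ for all small $v$. Finally, $|h^{-1}(y+v)-h^{-1}(y)|\le|g_v|$.
\end{proof}

\subsection{Growth of higher derivatives}
For $j\in\Z^m$ write $F^j=F_1^{j_1}\cdots F_m^{j_m}$ and $|j|=\max_i|j_i|$.

\begin{prop}\label{prop_growth}
There is $b>0$ such that for every sufficiently large $k$ and some $C_k>0$
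\[
\|D^kF^j\|_0\le C_k\,n^b\quad\text{whenever } n\ge1 \text{ and } |j|\le n .
\]
\end{prop}

Fix $k\ge2$. For $g\in\Gamma$ put $N(g,r)=\sup_x\|D^kg_{x,r}(0)\|$. This number is finite, because
\begin{equation}\label{eq_Dk}
D^kg_{x,r}(0)=\frac{s(x,r)^k}{s(gx,r)}\,A(gx)\,D^kg(x)\big(A(x)^{-1}\cdot\,,\dots,A(x)^{-1}\cdot\,\big).
\end{equation}

\begin{lemma}\label{lemma_N}
\begin{enumerate}
\item[(i)] $N(g,r/\Lambda)\le\kappa^{-1}2^{-k}N(g,r)$ for all $g\in\Gamma$ and $r>0$.
\item[(ii)] For every $\theta>0$ there is $r_1=r_1(k,\theta)>0$ with the following property. If $r\le r_1$ and $N(g,r),N(g',r)\le1$, then
\[
N(gg',r)\le N(g,r)+N(g',r)+\theta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from~\eqref{eq_Dk} and~\eqref{eq_scale}.

For (ii), let $|\xi|\le1$ and $y=P_{x,r}\xi$. Then $\dG(gx,gy)=\dG(x,y)\le Cr$ by~\eqref{eq_chart}. By Lemma~\ref{lemma_s}, the lengths $s(y,r)$ and $s(gy,r)$ are comparable to $s(x,r)$ and $s(gx,r)$ respectively. Hence
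\[
\|D^kg_{x,r}(\xi)\|\le C^{k+1}\|D^kg_{y,r}(0)\|\le C^{k+1},
\]
and the same holds for $g'$. By Lemma~\ref{lemma_flat}, if $r$ is small then all rescaled maps are as close as we wish to orthogonal maps on the unit ball, uniformly in the base point and in the element of $\Gamma$. Apply Lemma~\ref{lemma_comp}(a) to $g_{g'x,r}\circ g'_{x,r}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_growth}]
Let $q$ be the largest integer with $\kappa^{-1}2^{-k}\le3^{-q}$. Since $\log2/\log3>1/2$, we have $q\ge k/2$ for large $k$. Put $\theta=3^{-q}$ and $N_n(r)=\max_{|j|\le n}N(F^j,r)$. Every $j$ with $|j|\le2n$ is a sum of two vectors of norm at most $n$. So, for $r\le r_1(k,\theta)$, part (ii) of the lemma gives
\[
N_n(r)\le1\quad\Longrightarrow\quad N_{2n}(r)\le2N_n(r)+\theta .
\]
Assume that $r\le r_1$ and $N_n(r)\le1$. By part (i), $N_n(r/\Lambda)\le3^{-q}$. Applying the last implication $q$ times we get $N_{2^in}(r/\Lambda)\le3^{i-q}$ for $i\le q$. In particular
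\[
N_{2^qn}(r/\Lambda)\le1 .
\]
Thus one change of scale pays for $q$ doublings of the number of iterates.

By part (i) we can pick $r_*\le r_1$ with $N_1(r_*)\le1$. Then $N_{2^{qi}}(r_*\Lambda^{-i})\le1$ for all $i\ge0$. By~\eqref{eq_scale}, $s(x,r_*\Lambda^{-i})\ge\kappa^i\inf s(\cdot,r_*)$. Hence~\eqref{eq_Dk} yields
\[
\|D^kF^j\|_0\le C_k\,\kappa^{-ik}\quad\text{for } |j|\le2^{qi}.
\]
Given $n$, take $i=\lceil q^{-1}\log_2n\rceil$. Since $k/q\le2$, the proposition follows with $b=2\log_2(1/\kappa)$.
\end{proof}

\subsection{The cohomological equation and the end of the proof}
The periodic map $u=h^{-1}-\id$ solves the cohomological equations
\[
u(y+\alpha_i)-u(y)=(F_i-\id-\alpha_i)(h^{-1}y),\qquad i=1,\dots,m .
\]
So far the right hand sides are only H\"older continuous, so the linear theory gives no derivatives. Instead we sum the equations along orbits and substitute $y=h(x)$. This gives $F^j(x)-j\cdot\alpha=h(x)+u(h(x)+j\cdot\alpha)$. Consider the smooth maps
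\[
h_n=n^{-m}\sum_{j\in\{0,\dots,n-1\}^m}(F^j-j\cdot\alpha).
\]
By Lemmas~\ref{lemma_holder} and~\ref{lemma_rate}, and by Proposition~\ref{prop_growth},
\[
\Big\|h_n-h-\int u\,\Big\|_0\le\mathrm{const}\cdot n^{-a},\qquad\|D^kh_n\|_0\le C_kn^b,
\]
where $a>0$ and $b$ do not depend on $k$. The differences $w_i=h_{2^{i+1}}-h_{2^i}$ are periodic. For $l<k$ the Landau--Kolmogorov inequality gives
\[
\|D^lw_i\|_0\le C_k\|w_i\|_0^{1-l/k}\|D^kw_i\|_0^{l/k}\le C_k'\,2^{\,i(bl/k-a(1-l/k))}.
\]
For any given $l$ the exponent is negative once $k$ is large. Hence $\sum w_i$ converges in every $C^l$ norm, and $h$ is smooth.

The identity $Dh(gx)Dg(x)=Dh(x)$ shows that the critical set of $h$ is $\Gamma$-invariant. It is closed. It is not all of $\R^d$, by Sard's theorem. By minimality it is empty. Therefore $h$ descends to a smooth diffeomorphism of $\T^d$ which conjugates each $f_i$ to the translation by $\alpha_i$. \hfill$\square$

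\subsection{Proof of Corollary~\ref{cor_boot}}
Let $hfh^{-1}$ be the translation by a Diophantine vector $\alpha$, and let $B\in GL(d,\Z)$ be the action of $h$ on homology. Then $f$ is homotopic to the identity. Its rotation vector is $B^{-1}\alpha$, which is again Diophantine. The iterates $f^n$ are conjugates of isometries by one quasiconformal map, so $f$ is uniformly quasiconformal.

The Main Theorem provides a smooth conjugacy $h_0$ from $f$ to the translation by $B^{-1}\alpha$. The map $h\circ h_0^{-1}$ intertwines two minimal translations. Write its lift as a linear map plus a periodic map $w$. The increment of $w$ under the translation is constant and has zero mean, so $w$ is invariant and hence constant. Thus $h\circ h_0^{-1}$ is affine, and $h$ is a smooth diffeomorphism. \hfill$\square$

\section{Local rigidity of smooth stable foliations}\label{sec_anosov}

We now prove Theorem~\ref{thm_anosov}. Put $k=\ell-1\ge1$ and choose $\beta\in(0,1)$ with $\nu(L)<k+\beta<\nu$. As before, $[\varphi]$ is the $\beta$-H\"older seminorm of $D^k\varphi$. Let $L_s$ and $L_u$ be the restrictions of $L$ to $E^s$ and $E^u$, and put
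\[
J=\lceil\|L_s^{-1}\|\rceil,\qquad\omega=\|L_u\|\,\|L_u^{-1}\|^{k+\beta}.
\]
Replacing $L$ and $f$ by the same iterate changes neither $h$ nor the foliations. Since $k+\beta>\nu(L)$, we may therefore assume that
\begin{equation}\label{eq_gap}
J\omega<1/4 .
\end{equation}
Below, $o(1)$ denotes quantities which tend to $0$ as $\mathcal U$ shrinks, uniformly in all other variables.

\subsection{Holonomies and the dynamics on the space of leaves}
We lift $f$ and $h$ to $\R^d$ and keep the notation. Then $f-L$ and $h-\id$ are periodic, and $\|h-\id\|_0=o(1)$. Let $\pi^s$ and $\pi^u$ be the projections onto $E^s$ and $E^u$. The map $h^u=\pi^uh$ is constant on stable leaves. The unstable leaves are the sets $W_v=h^{-1}(v+E^u)$, $v\in E^s$.

By the unstable manifold theorem~\cite{HPS}, each $W_v$ is a graph over $E^u$. The derivatives of these graphs of orders $1,\dots,\ell$ are bounded uniformly in $v$ and $f\in\mathcal U$. For a fixed smooth $f$, the derivatives of each higher order are bounded uniformly in $v$. We use $\pi^u$ as a coordinate on $W_v$. In these coordinates the maps $h^u|_{W_v}$, $f\colon W_v\to W_{Lv}$ and the stable holonomy $W_v\to W_{v'}$ become maps $H_v$, $F_v$ and $T_{v,v'}$ of $E^u$. They satisfy
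\begin{equation}\label{eq_rel}
H_{Lv}F_v=L_uH_v,\qquad T_{v,v'}=H_{v'}^{-1}H_v,\qquad T_{Lv,Lv'}=F_{v'}T_{v,v'}F_v^{-1}.
\end{equation}
We have $F_v=L_uG_v$ with $\|G_v^{\pm1}-\id\|_{C^\ell}=o(1)$. The second relation in~\eqref{eq_rel} shows that
\begin{equation}\label{eq_C0}
\|T_{v,v'}-\id\|_0=o(1)\quad\text{for all } v,v',
\end{equation}
however far apart $v$ and $v'$ are. This estimate will play the role of Lemma~\ref{lemma_flat}.

\subsection{A uniform bound for long holonomies}

\begin{lemma}\label{lemma_hol}
If $\mathcal U$ is small enough and the stable foliation of $f\in\mathcal U$ is $C^\nu$, then $[T_{v,v'}]\le1$ for all $v,v'\in E^s$.
\end{lemma}

\begin{proof}
Let $N(R)=\sup\{[T_{v,v'}]:|v-v'|\le R\}$.

{\it Step 1: $N(R)\le3$ for small $R$.} Cover $\T^d$ by finitely many $C^\nu$ charts of the stable foliation. For small $|v-v'|$ the map $T_{v,v'}$ is locally a holonomy within one chart, between uniformly transverse and uniformly smooth discs. So $T_{v,v'}-\id$ is bounded in the $C^{\nu'}$ norm for some $\nu'>k+\beta$, with a bound which depends on $f$. By uniform continuity of $h^{-1}$, $\|T_{v,v'}-\id\|_0\to0$ as $|v-v'|\to0$. By interpolation, $N(R)\to0$ as $R\to0$. This is the only place where the hypothesis on the foliation is used.

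{\it Step 2: if $N(R)\le3$, then $N(R)\le1$.} Let $|v-v'|\le R$. By~\eqref{eq_rel},
\[
T_{Lv,Lv'}=L_u\circ\big(G_{v'}T_{v,v'}G_v^{-1}\big)\circ L_u^{-1}.
\]
Lemma~\ref{lemma_comp}(b) and~\eqref{eq_C0} give $[T_{Lv,Lv'}]\le3\omega+o(1)$.

Now divide the segment from $v$ to $v'$ into $J$ equal parts. The preimage of each part under $L$ has length at most $R$. Hence the holonomy along each part has seminorm at most $3\omega+o(1)$. All partial compositions of these holonomies are again holonomies, so they satisfy~\eqref{eq_C0} and have seminorm at most $3$. Applying Lemma~\ref{lemma_comp}(b) $J-1$ times and using~\eqref{eq_gap}, we get $[T_{v,v'}]\le3J\omega+o(1)\le1$.

{\it Step 3: if $N(R)\le1$, then $N(2R)\le3$.} Divide the segment into two halves and apply Lemma~\ref{lemma_comp}(b) and~\eqref{eq_C0} once more.

The smallness of $\mathcal U$ required in Steps 2 and 3 does not depend on $R$. Starting from Step 1 and alternating Steps 2 and 3, we obtain $N(R)\le1$ for every $R$.
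\end{proof}

\subsection{Averaging over the linear foliation}
Let $u=\pi^u(h^{-1}-\id)$, a continuous periodic map. Then $H_{v'}^{-1}(w)=w+u(v'+w)$, and hence
\[
T_{v,v'}(y)=H_v(y)+u(v'+H_v(y)).
\]
The subspace $E^s$ projects to a dense subgroup of $\T^d$. So the averages of $u(v'+w)$ over large balls of $v'\in E^s$ converge to $\int u$, uniformly in $w$. Thus $H_v+\int u$ is a uniform limit of averages of the maps $T_{v,v'}$. By Lemma~\ref{lemma_hol}, $H_v$ is $C^{k+\beta}$ and $[H_v]\le1$. Since $\|H_v-\id\|_0=o(1)$, interpolation gives
\begin{equation}\label{eq_H}
\|H_v-\id\|_{C^k}=o(1).
\end{equation}

\subsection{Proof of Theorem~\ref{thm_anosov}}
The regularity $k+\beta$ exceeds de la Llave's critical value $\log\mu_+/\log\mu_-$, and the rest is a version of his bootstrap~\cite{L}. Let $\sigma=\sup_v\|DF_v^{-1}\|_0$. By~\eqref{eq_gap}, for small $\mathcal U$ we have $\sigma<1$ and $\|L_u\|\sigma^{k+\beta}<1$.

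Fix $v_0\in E^s$ and $y_0\in E^u$. Put $v_n=L^{-n}v_0$, $\Phi_n=F_{v_n}^{-1}\cdots F_{v_1}^{-1}$ and $y_n=\Phi_n(y_0)$. Then $H_{v_0}=L_u^nH_{v_n}\Phi_n$. For every $i\ge1$ we have $\|D^i\Phi_n\|_0\le C_i\sigma^n$. Indeed, by induction on $i$ the chain rule gives $\|D^i\Phi_{n+1}\|_0\le\sigma\|D^i\Phi_n\|_0+C_i'\sigma^{2n}$.

Let $Q_n$ be the Taylor polynomial of degree $k$ of $H_{v_n}$ at $y_n$. On the unit ball about $y_0$ we have $|\Phi_n-y_n|\le\sigma^n$, and therefore
\[
|H_{v_0}-L_u^nQ_n\Phi_n|\le\|L_u\|^n\sigma^{n(k+\beta)}\to0 .
\]
Consecutive approximations differ by $L_u^nR_n\Phi_n$, where
\[
R_n=L_uQ_{n+1}F_{v_{n+1}}^{-1}-Q_n .
\]
By~\eqref{eq_rel} the $k$-jet of $R_n$ at $y_n$ vanishes. By~\eqref{eq_H} the derivatives of $R_n$ of each order are bounded on the unit ball about $y_n$, uniformly in $n$. Hence $\|D^iR_n\|\le C_i\sigma^{n\max(k+1-i,0)}$ at the points in question. In the chain rule for $R_n\Phi_n$, the factor $D^iR_n$ is accompanied by $i$ derivatives of $\Phi_n$. It follows that the $C^l$ norm of $L_u^nR_n\Phi_n$ on the unit ball is at most $C_l(\|L_u\|\sigma^{k+1})^n$, for every $l$. So the maps $H_v$ are uniformly smooth.

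Thus $h^u$ is uniformly smooth along unstable leaves and constant along stable leaves. Journ\'e's lemma~\cite{J} states that a function which is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth. Hence $h^u$ is smooth. By~\eqref{eq_H} it is a submersion, and $\ker Dh^u$ is the stable distribution of $f$.

This distribution is transverse to $E^u$. Therefore $\pi^s+h^u$ descends to a local diffeomorphism of $\T^d$ homotopic to the identity, that is, to a diffeomorphism. It takes the stable foliation of $f$ to that of $L$. \hfill$\square$

\begin{proof}[Proof of Corollary~\ref{cor_anosov}]
Apply Theorem~\ref{thm_anosov} to $f$ and to $f^{-1}$. Both components of $h$ are then smooth. The kernels of their differentials are the stable and the unstable distributions of $f$. Hence $Dh$ is everywhere invertible, and $h$ is a smooth diffeomorphism.
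\end{proof}

\begin{thebibliography}{KSW}

\bibitem[BL]{BL} Y. Benoist, F. Labourie, {\it Sur les diff\'eomorphismes d'Anosov affines \`a feuilletages stable et instable diff\'erentiables.} Invent. Math. 111 (1993).

\bibitem[CNP]{CNP} D. Coronel, A. Navas, M. Ponce, {\it On bounded cocycles of isometries over minimal dynamics.} J. Mod. Dyn. 7 (2013).

\bibitem[FKh]{FKh} B. Fayad, K. Khanin, {\it Smooth linearization of commuting circle diffeomorphisms.} Ann. of Math. 170 (2009).

\bibitem[FKr]{FKr} B. Fayad, R. Krikorian, {\it Some questions around quasi-periodic dynamics.} Proceedings of the ICM, Rio de Janeiro, 2018.

\bibitem[FlK]{FlK} L. Flaminio, A. Katok, {\it Rigidity of symplectic Anosov diffeomorphisms on low dimensional tori.} Ergodic Theory Dynam. Systems 11 (1991).

\bibitem[G]{G} A. Gogolev, {\it Bootstrap for local rigidity of Anosov automorphisms on the 3-torus.} Comm. Math. Phys. 352 (2017).

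\bibitem[Gu]{Gu} R. Gu, {\it Smooth stable foliations of Anosov diffeomorphisms.} Preprint, 2023.

\bibitem[Ha]{Ha} B. Hasselblatt, {\it Bootstrapping regularity of the Anosov splitting.} Proc. Amer. Math. Soc. 115 (1992).

\bibitem[Hei]{Hei} J. Heinonen, {\it Lectures on analysis on metric spaces.} Springer, 2001.

\bibitem[H]{H} M. Herman, {\it Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations.} Publ. Math. IH\'ES 49 (1979).

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub, {\it Invariant manifolds.} Lecture Notes in Math. 583, Springer, 1977.

\bibitem[HK]{HK} S. Hurder, A. Katok, {\it Differentiability, rigidity and Godbillon--Vey classes for Anosov flows.} Publ. Math. IH\'ES 72 (1990).

\bibitem[J]{J} J.-L. Journ\'e, {\it A regularity lemma for functions of several variables.} Rev. Mat. Iberoamericana 4 (1988).

\bibitem[KS]{KS} B. Kalinin, V. Sadovskaya, {\it Rigidity of strong and weak foliations.} arXiv:2509.13986.

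\bibitem[KSW]{KSW} B. Kalinin, V. Sadovskaya, Z. Wang, {\it Global smooth rigidity for toral automorphisms.} arXiv:2407.13877.

\bibitem[Ka]{Ka} N. Karaliolios, {\it Local rigidity of Diophantine translations in higher-dimensional tori.} Regul. Chaotic Dyn. 23 (2018).

\bibitem[L]{L} R. de la Llave, {\it Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems.} Comm. Math. Phys. 150 (1992).

\bibitem[Mar]{Mar} G. J. Martin, {\it The Hilbert--Smith conjecture for quasiconformal actions.} Electron. Res. Announc. Amer. Math. Soc. 5 (1999).

\bibitem[Mo]{Mo} J. Moser, {\it A rapidly convergent iteration method and non-linear differential equations, II.} Ann. Scuola Norm. Sup. Pisa 20 (1966).

\bibitem[N]{N} M. H. A. Newman, {\it A theorem on periodic transformations of spaces.} Quart. J. Math. 2 (1931).

\bibitem[NS]{NS} A. Norton, D. Sullivan, {\it Wandering domains and invariant conformal structures for mappings of the 2-torus.} Ann. Acad. Sci. Fenn. Math. 21 (1996).

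\bibitem[V]{V} J. V\"ais\"al\"a, {\it Lectures on $n$-dimensional quasiconformal mappings.} Lecture Notes in Math. 229, Springer, 1971.

\bibitem[Y]{Y} J.-C. Yoccoz, {\it Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne.} Ann. Sci. \'Ecole Norm. Sup. 17 (1984).

\end{thebibliography}
\end{document}
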